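\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\artanh}{artanh}

\title[Open ASEP in higher dimensions]{The maximal current phase of asymmetric simple exclusion processes with open boundaries in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the steady state of the asymmetric simple exclusion process on a $d$-dimensional cylinder of length $n$ between two reservoirs. For $d=1$, the centered cumulative density in the maximal current phase is of order $\sqrt n$, and its scaling limit is a Brownian motion plus a Brownian excursion. No exact solution is known for $d\ge2$. For $d\ge3$ we find the scaling limit in the whole maximal current phase and on its boundary. The excursion is replaced by a deterministic multiple of $\log\sin\pi x$, and the current exceeds its bulk maximum by $(\pi^2D^2/m+o(1))n^{-2}$. At distance $1\ll k\ll n$ from the entrance, the excess density is asymptotic to $D/(mk)$. Here $m$ is the drift and $D$ is the Green--Kubo diffusion coefficient. For $d=2$ the excess current lies between constant multiples of $n^{-2}\log n$ and $n^{-2}\log^2n$. This confirms the decay law and the upper critical dimension predicted by Krug and by Janssen and Oerding. The main step is a sharp bound on the entropy production away from the reservoirs, valid however strongly they drive the system.
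\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}

A driven lattice gas between two sufficiently strong reservoirs carries the largest current that its bulk allows. In this \emph{maximal current phase} the steady state is critical without any tuning of parameters. The influence of the boundaries decays as a power of the distance, with an exponent and an amplitude that are expected not to depend on the reservoirs. The phenomenon was discovered by Krug \cite{Krug}, and the standard model for it is the asymmetric simple exclusion process (ASEP) with open boundaries.

We consider this model in dimension $d$. Let $\mathbb T=(\Z/L\Z)^{d-1}$ with $L\ge3$, and let $M=L^{d-1}$. For an integer interval $I$ put $\Lambda_I=I\times\mathbb T$. We call $\{k\}\times\mathbb T$ the $k$-th \emph{layer}. Particles occupy the cylinder $\Lambda_{[1,n]}$, at most one per site, and the parameters are
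\[
\alpha,\beta>0,\qquad \gamma,\delta\ge0,\qquad 0\le q<1,\qquad s>0.
\]
A particle at $x$ attempts a jump to $x+e_1$ at rate $1$, to $x-e_1$ at rate $q$, and to each of $x\pm e_i$, $i\ge2$, at rate $s$. The jump takes place if the target is an empty site of the cylinder. Each site of the first layer is filled at rate $\alpha$ and emptied at rate $\gamma$. Each site of the last layer is emptied at rate $\beta$ and filled at rate $\delta$.

Write $m=1-q$. The reservoir densities $\rho_a,\rho_b$ are the solutions in $(0,1)$ of
\begin{equation}\label{eq:rho}
\alpha=m\rho_a+\frac{\gamma\rho_a}{1-\rho_a},\qquad
\beta=m(1-\rho_b)+\frac{\delta(1-\rho_b)}{\rho_b}.
\end{equation}
We set $\rho_a=1$, respectively $\rho_b=0$, if there is no such solution. These are the densities used in \cite{BW}. The maximal current phase is the region $\rho_a>1/2>\rho_b$.

Let $\pi=\pi_n$ be the unique stationary distribution, $\E$ its expectation, and $\tau_x\in\{0,1\}$ the occupation of the site $x$. For $x$ in layer $k$, the density and the current are
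\[
\rho_n(k)=\E\tau_x,\qquad J_n=\E\big[\tau_x(1-\tau_{x+e_1})-q\tau_{x+e_1}(1-\tau_x)\big].
\]
The current does not depend on $k<n$. The centered cumulative density is
\[
h_n(x)=\frac1M\sum_{y:\,y_1\le nx}\Big(\tau_y-\frac12\Big),\qquad x\in[0,1].
\]

For $d=1$ the steady state is given by the matrix ansatz \cite{DEHP}. In the maximal current phase, $J_n-m/4$ is of order $1/n$ and $\rho_n(k)-1/2$ decays like $k^{-1/2}$. Derrida, Enaud and Lebowitz \cite{DEL} for $q=\gamma=\delta=0$, and Bryc and Wang \cite{BW} in general, showed that $h_n/\sqrt n$ converges to a multiple of the sum of a Brownian motion and an independent Brownian excursion. On the boundary of the phase a Brownian meander takes the place of the excursion \cite{BW}. See \cite{WWY,BZ,SY} for later developments, which also rest on the exact solution.

For $d\ge2$ the picture comes from physics. Krug \cite{Krug} obtained a decay $k^{-1}$ from a deterministic equation with a finite diffusion coefficient, and attributed the exponent $1/2$ to anomalous diffusion in one dimension. Using the renormalization group, Janssen and Oerding \cite{JO} found that the upper critical dimension is two, and that the decay there is $k^{-1}(\log k)^{2/3}$.

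Two rigorous results are closest to ours. Bahadoran \cite{Bah} established the phase diagram in every dimension. In the maximal current phase his result says that the bulk density tends to $1/2$, without a rate. Benois, Esposito, Marra and Mourragui \cite{BEMM}, building on \cite{EMY}, derived the time-dependent viscous Burgers equation for $d\ge3$. They assume that the initial density and both reservoir densities are within $O(1/n)$ of $1/2$. To our knowledge, even the exponents have not been determined for fixed reservoirs in any dimension $d\ge2$.

\subsection{Main results}

The limits depend on the microscopic dynamics through $m$ and one further constant. Let $\sigma_x=2\tau_x-1$. Run the same bulk dynamics on $\Z^d$, started from the Bernoulli measure of density $1/2$, and denote the expectation by $\E^{\rm eq}$. The Green--Kubo diffusion coefficient in the direction of the drift is
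\begin{equation}\label{eq:D}
D=\frac{1+q}2+\frac{m^2}4\lim_{\mu\downarrow0}\int_0^\infty e^{-\mu t}\sum_{x\in\Z^d}\E^{\rm eq}\big[\sigma_x(0)\sigma_{x+e_1}(0)\,\sigma_0(t)\sigma_{e_1}(t)\big]dt .
\end{equation}
For $d\ge3$ the limit exists, and $(1+q)/2<D<\infty$. This goes back to \cite{EMY,LY}; a proof is contained in Appendix \ref{app}.

Limits below are taken along arbitrary sequences of pairs $(n,L)$ with $n\to\infty$. The condition $M/n\to\infty$ holds, for example, when $L=n$ and $d\ge3$.

\begin{theorem}[Maximal current phase]\label{T1}
Let $d\ge3$, $\rho_a>1/2>\rho_b$ and $M/n\to\infty$. Then
\[
n^2\Big(J_n-\frac m4\Big)\to\frac{\pi^2D^2}m,\qquad
n\Big(\rho_n(\lfloor nx\rfloor)-\frac12\Big)\to\frac{\pi D}m\cot\pi x,
\]
the latter locally uniformly in $(0,1)$. For every $x\in(0,1)$,
\[
h_n(x)-h_n(1/2)\to\frac Dm\log\sin\pi x\quad\text{in }L^2 .
\]
Moreover,
\begin{equation}\label{eq:krug}
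\rho_n(k)-\frac12\sim\frac D{mk}\qquad\text{whenever }k\to\infty\text{ and }k/n\to0 .
\end{equation}
\end{theorem}

The two Brownian meanders of \cite{BW} also have deterministic counterparts.

\begin{theorem}[Boundary of maximal current phase]\label{T2}
Let $d\ge3$ and $M/n\to\infty$. If $\rho_a>1/2=\rho_b$, then the first three conclusions of Theorem \ref{T1} hold with the limits
\[
\frac{\pi^2D^2}{4m},\qquad \frac{\pi D}{2m}\cot\frac{\pi x}2,\qquad \frac Dm\log\Big(\sqrt2\sin\frac{\pi x}2\Big).
\]
If $\rho_a=1/2>\rho_b$, they hold with the limits
\[
\frac{\pi^2D^2}{4m},\qquad -\frac{\pi D}{2m}\tan\frac{\pi x}2,\qquad \frac Dm\log\Big(\sqrt2\cos\frac{\pi x}2\Big).
\]
\end{theorem}

Theorem \ref{T4} below also covers the crossover to $\rho_a=\rho_b=1/2$. At that point the variance of $h_n(x)-h_n(1/2)$ is of order $n/M$ for $x\ne1/2$, so the condition $M/n\to\infty$ cannot be dropped there.

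In two dimensions the power $n^{-2}$ persists, but it carries a logarithmic correction.

\begin{theorem}[Critical dimension]\label{T3}
Let $d=2$ and $\rho_a>1/2>\rho_b$. There are constants $c,C>0$ such that for all large $n$ and all $L\ge n$,
\[
c\,\frac{\log n}{n^2}\le J_n-\frac m4\le C\,\frac{\log^2n}{n^2},
\]
and $\sum_{i=k}^{2k}|\rho_n(i)-1/2|\le C\log k$ for $2\le k\le n/4$.
\end{theorem}

Section \ref{sec:prelim} collects identities satisfied by the steady state, and Section \ref{sec:apriori} contains the main estimate. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{sec:d3}, and Theorem \ref{T3} in Section \ref{sec:d2}. Appendix \ref{app} treats the linear equation that identifies $D$.

\subsection{Overview of the proof}

Suppose that $J=m\rho(1-\rho)-D\nabla\rho$ in the bulk. With $\rho=1/2+v/n$ and $J=m/4+\lambda/n^2$, this becomes the Riccati equation
\begin{equation}\label{eq:riccati}
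Dv'+mv^2+\lambda=0 .
\end{equation}
The limit in Theorem \ref{T1} is the solution that blows up at both ends of $(0,1)$. To justify \eqref{eq:riccati} one needs the entropy production per unit cross-section to be $O(n^{-3})$. With fixed reservoirs it is of order one, because of the boundary layers. This is why the global entropy estimates of \cite{EMY,BEMM} do not apply.

The first ingredient is therefore a local estimate, Proposition \ref{prop:main}. Let $\cP_k$ be the entropy production of the marginal of $\pi$ on the sites at distance at least $k$ from the reservoirs. As in the work of Holley and Stroock \cite{HS} and Fritz \cite{Fritz}, it equals an entropy flux through the two ends of this region. We express the flux through the conditional mean of one spin given the others. At density $1/2$ its leading term is cubic, and monotonicity shows that this term essentially has a favorable sign. The remainder is a conditional covariance, which we bound using the orthogonality of martingale differences and the transience of $\Z^d$. For $d\ge3$ the outcome is, roughly,
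\[
\cP_{4k}\le C(\cP_k/k)^{3/4}+Ck^{-3}.
\]
Since $3/4<1$, iteration gives $\cP_k\le Ck^{-3}$ from any initial bound.

The second ingredient is a compactness argument. Multiplied by $n^2$, the local correlation functions converge along subsequences to a finite-energy solution of a linear equation. A uniqueness theorem for this equation gives $Dv'+mv^2+\lambda=-V$, where $V\ge0$ is a limit of variances. If the reservoir densities are $1/2+O(1/n)$, the global entropy balance forces $V=0$. Comparison with such systems bounds $\lambda$ from below in general. The bound is the largest value for which $v$ can stay finite on $(0,1)$, so again $V=0$.

\begin{remark}
Three questions are left open. We do not identify the fluctuations of $h_n$ around its mean for $d\ge3$, which we expect to be Gaussian and of order $\sqrt{n/M}$. We do not identify the limit when $M/n$ stays bounded, where the crossover to the Brownian excursion should occur. For $d=2$, the prediction of \cite{JO} suggests the power $4/3$ of the logarithm in Theorem \ref{T3}, and we only obtain the bounds $1$ and $2$.
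\end{remark}

\section{Entropy production and correlation functions}\label{sec:prelim}

From now on $d\ge2$, $M\ge n$ and $\rho_a\ge1/2\ge\rho_b$. The rates $\alpha,\beta$ may depend on $n$ but stay bounded, and the other rates are fixed. Constants $c,C$ depend only on $d,q,s$ and a bound on the boundary rates. We write
\[
\rho(k)=\rho_n(k),\qquad \Delta=J_n-\frac m4,\qquad \sigma_A=\prod_{x\in A}\sigma_x,\qquad \bar\sigma_A=\frac1{|A|}\sum_{x\in A}\sigma_x .
\]
Conditioning on a set of sites means conditioning on their spins, and $\|\cdot\|_p$ is the norm in $L^p(\pi)$. Put $s_1=(1+q)/2$ and $s_i=s$ for $i\ge2$. For a bond $b$ parallel to $e_i$, let $s_b=s_i$. A superscript $b$ denotes the exchange of the endpoints of $b$. The current from $x$ to $z=x+e_1$ is
\begin{equation}\label{eq:j}
j_{xz}=\frac m4(1-\sigma_x\sigma_z)+\frac{s_1}2(\sigma_x-\sigma_z).
\end{equation}

\subsection{Symmetry and comparison}\label{sec:compare}

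The measure $\pi$ has full support and is invariant under translations of $\mathbb T$. Reversing the order of the layers and replacing $\sigma$ by $-\sigma$ gives the same model with boundary rates $(\beta,\alpha,\delta,\gamma)$. We refer to this as the particle-hole duality.

The following facts are standard; see \cite{Lig} for $d=1$. If $\rho_a=\rho_b=\rho$, then $\pi$ is the Bernoulli measure $\nu_\rho$. Indeed, this holds for $d=1$, and the transverse exchanges preserve $\nu_\rho$. By the basic coupling, $\pi$ increases stochastically when $\alpha$ increases or $\beta$ decreases. Since
\[
J_n=\beta\rho(n)-\delta(1-\rho(n))=\alpha(1-\rho(1))-\gamma\rho(1),
\]
the current is nondecreasing in $\alpha$ and in $\beta$. By \eqref{eq:rho}, $\rho_a$ increases with $\alpha$ and $\rho_b$ decreases with $\beta$. In particular,
\begin{equation}\label{eq:sandwich}
\nu_{\rho_b}\preceq\pi\preceq\nu_{\rho_a}\qquad\text{and}\qquad\Delta\ge0 .
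\end{equation}

\subsection{Entropy production}

Let $H(X,Y)=X\log(X/Y)-X+Y$. This function is convex and homogeneous, and $H(X,Y)\ge(X-Y)^2/(2\max(X,Y))$. For a set of sites $Q$, let $\pi_Q$ be the marginal of $\pi$ on $Q$. For a bond $b\subset Q$, define
\[
p_b(Q)=\sum_\xi r_b(\xi)H\big(\pi_Q(\xi),\pi_Q(\xi^b)\big),\qquad
\cP(I)=\frac1M\sum_{b\subset\Lambda_I}p_b(\Lambda_I),
\]
where $r_b(\xi)$ is the rate of the jump $\xi\to\xi^b$. By convexity and homogeneity, $p_b(Q)$ increases with $Q$.

\begin{lemma}\label{lem:exchange}
Let $b=\{x,y\}\subset Q$. For every $S\subset Q\setminus b$,
\begin{equation}\label{eq:exchange}
\big\|\E[\sigma_x-\sigma_y\mid S]\big\|_2^2\le Cp_b(Q).
\end{equation}
For every family $\mathcal B$ of subsets of $Q\setminus b$,
\begin{equation}\label{eq:bessel}
s_b\sum_{B\in\mathcal B}\big(\E[\sigma_B(\sigma_x-\sigma_y)]\big)^2\le\Big(1+4|\mathcal B|\sum_\xi|\pi_Q(\xi)-2^{-|Q|}|\Big)p_b(Q).
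\end{equation}
\end{lemma}

\begin{proof}
For a configuration on $Q\setminus b$, let $P,P'$ be the probabilities of its two extensions with $\sigma_x\ne\sigma_y$. Then $p_b(Q)\ge s_b\sum(P-P')^2/\max(P,P')$. For a function $\Phi$ of the spins in $Q\setminus b$, the Cauchy--Schwarz inequality gives
\[
s_b\big(\E[\Phi(\sigma_x-\sigma_y)]\big)^2\le4p_b(Q)\sum\Phi^2\max(P,P').
\]
The last sum is at most $\E\Phi^2$, which proves \eqref{eq:exchange}. For \eqref{eq:bessel}, take $\Phi=\sum_Ba_B\sigma_B$ with $a_B=\E[\sigma_B(\sigma_x-\sigma_y)]$. Then use $\sum\Phi^22^{-|Q|}=\frac14\sum_Ba_B^2$ and $\Phi^2\le|\mathcal B|\sum_Ba_B^2$.
\end{proof}

We now compute $\cP(I)$ for $I=[k,l]$ from the fact that the generator applied to $\log\pi_{\Lambda_I}$ has mean zero. A transverse bond in $\Lambda_I$ contributes $-p_b$ to this mean. A bond between layers $i$ and $i+1$ of $\Lambda_I$ contributes $-p_b-m(\rho(i)-\rho(i+1))$. For $z\in\Lambda_I$, let
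\[
u^I_z=\E[\sigma_z\mid\Lambda_I\setminus\{z\}].
\]
Filling the site $z$ increases $\log\pi_{\Lambda_I}$ by $2\artanh u_z^I$. Hence
\begin{equation}\label{eq:balance}
\cP(I)=F(I)+\widehat F(I),\qquad F(I)=\E\Big[2j\artanh u_z^I-\frac m2u_z^I\Big].
\end{equation}
Here $z$ is in layer $k$, and $j=j_{z-e_1,z}$ if $k>1$, while $j=\alpha(1-\tau_z)-\gamma\tau_z$ if $k=1$. The term $\widehat F(I)$ comes from layer $l$, and is the image of $F$ under the particle-hole duality. With $u=u^I_z$, we have
\begin{equation}\label{eq:crude}
-C(1+u)\le\E[j\mid\Lambda_I\setminus\{z\}]\le C(1-u).
\end{equation}
It follows that $\cP(I)\le C$ for all $I$.

Suppose that $k=1$ and $\rho_a\le3/4$. Put $X=(1-u)/(2(1-\rho_a))$ and $Y=(1+u)/(2\rho_a)$, so that $2\artanh u=\log\frac{\rho_a}{1-\rho_a}+\log\frac YX$. By \eqref{eq:rho}, $\alpha(1-\rho_a)-\gamma\rho_a=m\rho_a(1-\rho_a)$. This gives
\begin{align}
F(I)&=J_n\log\frac{\rho_a}{1-\rho_a}-m\Big(\rho_a-\frac12\Big)-\E\big[\alpha(1-\rho_a)H(X,Y)+\gamma\rho_aH(Y,X)\big]\notag\\
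&\le J_n\log\frac{\rho_a}{1-\rho_a}-m\Big(\rho_a-\frac12\Big)-c(\rho(1)-\rho_a)^2.\label{eq:reservoir}
\end{align}
In particular, a reservoir of density $1/2$ contributes a nonpositive term to \eqref{eq:balance}. If $\rho_a=1/2+a_0/n$ and $\rho_b=1/2-a_1/n$ with $a_0,a_1=o(n)$, then expanding the logarithm yields
\begin{multline}\label{eq:global}
n^3\Big(\cP([1,n])+c(\rho(1)-\rho_a)^2+c(\rho(n)-\rho_b)^2\Big)\\
\le(4+o(1))\Big(n^2\Delta\,(a_0+a_1)+\frac m3(a_0^3+a_1^3)\Big).
\end{multline}

\subsection{Correlation functions}\label{sec:corr}

For a finite set $A$ and a bond $b=\{x,x+e_1\}$, let $\epsilon_b(A)=\mathbf 1_{x\in A}-\mathbf 1_{x+e_1\in A}$. For transverse bonds, let $\epsilon_b=0$. The exchange rate on $\{x,x+e_1\}$ is $s_1+\frac m4(\sigma_x-\sigma_{x+e_1})$. A direct computation shows that the bulk generator acts on the products $\sigma_A$, viewed as functions of $A$, by
\begin{equation}\label{eq:L}
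\cL\psi(A)=\sum_bs_b\big(\psi(A^b)-\psi(A)\big)+\frac m2\sum_b\epsilon_b(A)\big(\psi(A\cup b)-\psi(A\setminus b)\big).
\end{equation}
Thus $\psi(A)=\E\sigma_A$ satisfies $\cL\psi(A)=0$ if $A$ avoids the first and last layers. Since $\sum_b\epsilon_b(A)=0$, the operator $\cL$ annihilates every function of $|A|$.

When $|A|=2$, the terms of \eqref{eq:L} that involve singletons cancel, unless $A=\{x,x+e_1\}$. In that case they add up to
\begin{equation}\label{eq:source}
\frac m2\big(\psi(\{x+e_1\})-\psi(\{x\})\big).
\end{equation}

Let $X_i$ be the set of translation classes of $i$-point subsets of $\Z^d$, and let $X=\bigcup_{i\ge2}X_i$. We let $\cL$ act on functions on $X$ by giving them the value zero on singletons. The energy of such a function is
\[
\cE(\psi)=\sum_{i=1}^ds_i\sum_{B\ne\emptyset,\ 0,e_i\notin B}\big(\psi(B\cup\{0\})-\psi(B\cup\{e_i\})\big)^2 .
\]
Let $E=\{0,e_1\}$, and let $\mathbf 1_E$ be the indicator of its class. The next result is proved in Appendix \ref{app}.

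\begin{proposition}\label{prop:corrector}
Let $d\ge3$. There is a function $\chi$ on $X$ with the following properties.
\begin{enumerate}
\item $\chi(\{0,y\})\to0$ as $|y|\to\infty$, and $0<\cE(\chi)=\chi(E)<\infty$.
\item The limit in \eqref{eq:D} equals $\chi(E)$, so that $D=s_1+m^2\chi(E)/4$.
\item If $\cE(\psi)<\infty$ and $-\cL\psi=t\mathbf 1_E$ on $X$, then $\psi-t\chi$ is constant on each $X_i$.
\end{enumerate}
\end{proposition}

\section{A priori estimates}\label{sec:apriori}

Put $g_K=1$ if $d\ge3$, and $g_K=1+\log K$ if $d=2$.

\subsection{Conditional covariances}

Let $I$ be an interval with left endpoint $K$, and let $k_1\in I$. Order the sites of $\Lambda_I$ so that every $x$ with $x_1\le k_1$ precedes all sites $y$ with $y_1<x_1$. Let $\cF_x$ be generated by the spins that strictly precede $x$. Put $\ell=\min(K,L)$, and note that $\ell^{d-1}\ge K$ because $M\ge n$. For $1\le R\le\ell$, consider the patch
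\[
P_R(x)=x-Re_1+\{0\}\times\{0,\dots,R-1\}^{d-1},
\]
and define
\[
w_x=\E[\sigma_x\mid\cF_x],\qquad c_x^R=\Cov\big(\sigma_x,\bar\sigma_{P_R(x)}\mid\cF_x\big).
\]
Since $P_1(x)=\{x-e_1\}$, inequality \eqref{eq:exchange} gives
\begin{equation}\label{eq:pair}
\big\|\E[\sigma_x\sigma_{x-e_1}\mid\cF_x]-w_x^2\big\|_2\le\|c^1_x\|_2+C\,p_{\{x-e_1,x\}}(\Lambda_I)^{1/2}.
\end{equation}

The proof of the next lemma spreads a spin along a flow, an idea used by Jara and Menezes \cite{JM}. Here it is combined with martingale orthogonality, so that no reference measure is needed.

\begin{lemma}\label{lem:cov}
With $z$ any site of layer $K$,
\[
\frac1M\sum_{2K<x_1\le k_1}\|c^R_x\|_2^2\le C\Big(\sum_{t=R}^{\ell}t^{1-d}+k_1\ell^{1-d}\Big)\cP(I)+2\ell^{1-d}\|u^I_z\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\nabla_xY=\E[Y\mid\cF_x,\sigma_x]-\E[Y\mid\cF_x]$. Then $\Cov(\sigma_x,Y\mid\cF_x)=\E[\sigma_x\nabla_xY\mid\cF_x]$, which has $L^2$ norm at most $\|\nabla_xY\|_2$.

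The uniform distribution on $P_t(x)$ can be moved to the one on $P_{t+1}(x)$ by taking a step $-e_1$ and then spreading one coordinate at a time. This uses $O(t^{d-1})$ bonds, each of which carries mass $O(t^{1-d})$. Do this for $R\le t<\ell$, and then move in direction $-e_1$ to the projection $P'(x)$ of $P_\ell(x)$ onto layer $K$. We obtain a flow $(\theta_b)$, on bonds within layers $K,\dots,x_1-1$, such that
\[
\bar\sigma_{P_R(x)}=\bar\sigma_{P'(x)}+\sum_{b=\{y,y'\}}\theta_b(\sigma_y-\sigma_{y'}),\qquad
\sum_b\theta_b^2\le\Theta:=C\Big(\sum_{t=R}^{\ell}t^{1-d}+k_1\ell^{1-d}\Big).
\]
Therefore
\[
\|c_x^R\|_2^2\le2\Theta\sum_{b=\{y,y'\}}\|\nabla_x(\sigma_y-\sigma_{y'})\|_2^2+2\ell^{1-d}\sum_{y_1=K}\|\nabla_x\sigma_y\|_2^2 ,
\]
where the first sum is over bonds whose endpoints both come after $x$. Now sum over $x$, and use the orthogonality of martingale differences. For a fixed $b$, the sum is at most $\|\E[\sigma_y-\sigma_{y'}\mid\Lambda_I\setminus b]\|_2^2\le Cp_b(\Lambda_I)$. For a fixed $y$, it is at most $\|u_y^I\|_2^2$.
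\end{proof}

\subsection{Decay of the entropy production}

We consider two settings. The first one is needed only in order to treat the second.
\begin{itemize}
\item[(a)] Here $\rho_b=1/2$, $\bar k=n$, $I_k=[k,n]$, and $U_k=\|u_z^{I_k}\|_3^3$ with $z$ in layer $k$.
\item[(b)] Here $\bar k=\lfloor n/2\rfloor$, $I_k=[k,n+1-k]$, and $U_k=\|u_z^{I_k}\|_3^3+\|u_{z'}^{I_k}\|_3^3$ with $z$ in layer $k$ and $z'$ in layer $n+1-k$.
\end{itemize}

\begin{proposition}\label{prop:main}
In both settings, for $1\le K\le\bar k$,
\[
\sum_{k=K}^{\bar k}\big(\cP(I_k)+U_k\big)\le C\,\frac{g_K^3}{K^2}.
\]
\end{proposition}

\begin{proof}
The argument is run first in setting (a) and then in setting (b). Fix $K\ge2$ with $3K\le\bar k$, and let $k_1=\min(12K,\bar k)$. Order $\Lambda_{I_K}$ so that, for each $k$, the sites of $\Lambda_{I_k}$ precede all others. This order is admissible in Lemma \ref{lem:cov}. By Jensen's inequality,
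\begin{equation}\label{eq:wU}
\E|w_x|^3\le U_{x_1},\qquad K\le x_1\le k_1 .
\end{equation}
We abbreviate $p_b=p_b(\Lambda_{I_K})$ and $\cP=\cP(I_K)$. For $z$ in layer $k$, write $u_z=u_z^{I_k}$, and let $\cG_z$ be generated by the spins in $\Lambda_{I_k}\setminus\{z\}$. Finally, put
\[
\Av_z=\frac1{KM}\sum_{2K+2\le z_1\le k_1}.
\]

\smallskip\noindent\emph{Step 1: the entropy flux.}
Let $z$ be in layer $k\in[2K+2,k_1]$. Put $x=z-e_1$, $y=z-2e_1$, and
\[
\zeta_z=\big|\E[\sigma_x-\sigma_z\mid\cG_z]\big|+\big|\E[\sigma_x\sigma_z-w_x^2\mid\cG_z]\big| .
\]
We have $\cG_z\subset\cF_x$ and $\sigma_x\sigma_z-\sigma_x\sigma_y=\sigma_z(\sigma_x-\sigma_y)+\sigma_y(\sigma_z-\sigma_x)$. So \eqref{eq:exchange} and \eqref{eq:pair} give
\[
\|\zeta_z\|_2^2\le C\big(\|c_x^1\|_2^2+p_{\{x,z\}}+p_{\{x,y\}}\big).
\]
By Lemma \ref{lem:cov} and H\"older's inequality,
\begin{equation}\label{eq:zeta}
\Av_z\E\zeta_z^{3/2}\le C\Big(\frac{g_K\cP}K+\frac{U_K^{2/3}}{K^2}\Big)^{3/4}.
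\end{equation}

We drop the subscripts, and write $\hat\jmath=\E[j_{xz}\mid\cG]$ and $\Xi=2\hat\jmath\artanh u-mu/2$. Then $F(I_k)=\E\Xi$. Since $\E[w^2\mid\cG]\ge(\E[\sigma_x\mid\cG])^2\ge u^2-2\zeta$, formula \eqref{eq:j} gives
\begin{equation}\label{eq:jhat}
\frac m4\big(1-\E[w^2\mid\cG]\big)-\zeta\le\hat\jmath\le\frac m4(1-u^2)+2\zeta .
\end{equation}
We claim that, with $u_-=\max(-u,0)$,
\begin{equation}\label{eq:Xi}
\Xi\le-\frac m4|u|^3+\frac m8\E\big[|w|^3\mid\cG\big]+C\big(u_-^3+\zeta^{3/2}\big).
\end{equation}
For $u\ge0$, differentiation shows that $(1-u^2)\artanh u-u\le-\frac23u^3$. Together with \eqref{eq:jhat} and \eqref{eq:crude}, this gives
\[
\Xi\le-\frac m3u^3+C\min(\zeta,1-u)\artanh u .
\]
The last term is at most $Cu\zeta$ if $u\le1/2$, and at most $Cu^2\sqrt\zeta$ if $u>1/2$. For $-1/2\le u<0$, the lower bound in \eqref{eq:jhat} and the inequality $\artanh|u|\ge|u|$ give $\Xi\le C|u|(\E[w^2\mid\cG]+\zeta)$. For $u<-1/2$, inequality \eqref{eq:crude} gives $\Xi\le C\le8Cu_-^3$. In each case \eqref{eq:Xi} follows from Young's inequality.

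\smallskip\noindent\emph{Step 2: the negative part.}
We show that
\begin{equation}\label{eq:neg}
\Av_z\E(u_z)_-^3\le C\big((\cP/K)^{3/4}+g_K^3K^{-3}\big).
\end{equation}
Lower $\alpha$ so that $\rho_a$ becomes $1/2$, and denote the resulting steady state and expectation by $\pi^-$ and $\E^-$. Then $\pi^-\preceq\pi$. Order the whole cylinder by increasing layers, and let $w_y^-$ be the conditional mean of $\sigma_y$ under $\pi^-$, given the preceding spins. We have
\begin{equation}\label{eq:wminus}
\frac1M\sum_{y_1\le k_1}\E^-|w_y^-|^3\le Cg_K^3K^{-2}.
\end{equation}
Indeed, in setting (a) we have $\pi^-=\nu_{1/2}$, so $w^-_y=0$. In setting (b), the particle-hole dual of $\pi^-$ belongs to setting (a), and layers up to $n/2$ become layers beyond $n/2$. By Jensen's inequality and the proposition in setting (a), the left side of \eqref{eq:wminus} is then at most $Cg_n^3n^{-2}\le Cg_K^3K^{-2}$.

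For an integer $1\le r\le K$, consider the box
\[
Q=Q_r(z)=z+\{-r,\dots,-1\}\times\{0,\dots,\min(r,L)-1\}^{d-1}.
\]
It has at least $r^2$ sites. Join $z$ to each $y\in Q$ by a path that first moves in direction $-e_1$ and then stays in the layer of $y$. Such a path has length at most $dr$ and avoids $\Lambda_{I_{z_1}}\setminus\{z\}$. Apply \eqref{eq:exchange} to each of its bonds. As $z$ varies with $y-z$ fixed, each step of the path visits any given bond at most once. Hence
\begin{equation}\label{eq:box}
\Av_z\big\|u_z-\E[\bar\sigma_Q\mid\cG_z]\big\|_2^2\le Cr^2\cP/K .
\end{equation}
For $t>0$, Chebyshev's and Jensen's inequalities give
\[
t^2\,\pi(u_z<-3t)\le2\big\|u_z-\E[\bar\sigma_Q\mid\cG_z]\big\|_2^2+2\E(-\bar\sigma_Q-2t)_+^2 .
\]
The last integrand is decreasing in $\sigma$, so we may replace $\E$ by $\E^-$ there. Let $Z=|Q|^{-1}\sum_{y\in Q}(\sigma_y-w_y^-)$. Under $\pi^-$ this is an average of bounded martingale differences, so $\E^-Z^{16}\le C|Q|^{-8}\le Cr^{-16}$. By convexity,
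\[
(-\bar\sigma_Q-2t)_+^2\le2t^{-14}Z^{16}+\frac2{|Q|}\sum_{y\in Q}(|w_y^-|-t)_+^2 .
\]
Combining these bounds with \eqref{eq:box}, we obtain
\begin{equation}\label{eq:tail}
\Av_zt^3\pi(u_z<-3t)\le C\Big(\frac{tr^2\cP}K+\frac{t^3}{(tr)^{16}}+\frac t{KM}\sum_{y_1\le k_1}\E^-(|w_y^-|-t)_+^2\Big).
\end{equation}
Let $t_0=\max((\cP/K)^{1/4},1/K)$. For each $i\ge0$ with $2^it_0\le1$, use \eqref{eq:tail} with
\[
t=2^it_0,\qquad r=\lceil2^{-3i/4}/t_0\rceil\le K .
\]
The number being rounded is at least $1$. The first two terms in \eqref{eq:tail} are therefore at most $Ct_0^32^{-i/2}$ and $Ct_0^32^{-i}$. For the third term, use \eqref{eq:wminus} and the bound $\sum_it(|w|-t)_+^2\le2|w|^3$. Since $\E(u_z)_-^3\le Ct_0^3+C\sum_it^3\pi(u_z<-3t)$, inequality \eqref{eq:neg} follows.

\smallskip\noindent\emph{Step 3: iteration.}
In setting (a), $\widehat F(I_k)\le0$ by \eqref{eq:reservoir}. In setting (b), Steps 1 and 2 apply to $\widehat F(I_k)$ by the particle-hole duality. Put $Y_k=\cP(I_k)+\frac m4U_k$, so that $Y_k\le C$. By \eqref{eq:balance}, \eqref{eq:wU} and \eqref{eq:Xi},
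\[
Y_k\le\tfrac12Y_{k-1}+B_k,\qquad2K+2\le k\le k_1,
\]
where $B_k\ge0$, and $K^{-1}\sum_kB_k$ is at most a constant times the sum of the right sides of \eqref{eq:zeta} and \eqref{eq:neg}. Hence $\sum_{k=3K}^{k_1}Y_k\le C2^{-K}+2\sum_kB_k$. In terms of $A_K=K^3g_K^{-3}Y_K$, this reads
\begin{equation}\label{eq:iterate}
\sum_{k=3K}^{k_1}Y_k\le C\,\frac{g_K^3}{K^2}\big(1+A_K^{1/2}+A_K^{3/4}\big).
\end{equation}
Let $K_0=2$. As long as $12K_i<\bar k$, let $K_{i+1}$ minimize $Y_k$ over $[3K_i,4K_i]$. Then $A_{K_{i+1}}\le C(1+A_{K_i}^{3/4})$, so $A_{K_i}\le C$ for all $i$. The intervals $[3K_i,12K_i]$ cover $[6,\bar k]$, and $K_i$ grows geometrically. Summing \eqref{eq:iterate} over $i$ finishes the proof.
\end{proof}

\subsection{Estimates at a given scale}\label{sec:scale}

Let $N\le n$ and $0<\eta<1/4$, with $\eta N\ge16$. By Proposition \ref{prop:main} in setting (b), we can choose $K\in[\eta N/8,\eta N/4]$ such that
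\begin{equation}\label{eq:K}
\cP(I_K)+U_K\le Cg_N^3(\eta N)^{-3}.
\end{equation}
Order $\Lambda_{I_K}$ by decreasing layers, and define $w_x$ and $c_x^R$ accordingly, with $k_1=\lfloor(1-\eta)N\rfloor$. A primed sum runs over the layers $k\in[\eta N,(1-\eta)N]$, or over the sites $x$ in these layers.

\begin{lemma}\label{lem:scale}
We have
\begin{equation}\label{eq:w2}
N\Delta+\frac1M{\sum_x}'\E w_x^2\le\frac{Cg_N^2}{\eta^2N}.
\end{equation}
If $A\subset[-R,R]^d$ and $2\le|A|\le R\le\min(\eta N,L)/4$, then
\begin{equation}\label{eq:moments}
{\sum_k}'|\E\sigma_{A+ke_1}|\le C_{|A|}\frac{Rg_N^2}{\eta^2N}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega_x=\|c_x^1\|_2+p_{\{x-e_1,x\}}(\Lambda_{I_K})^{1/2}$. Lemma \ref{lem:cov} and \eqref{eq:K} give $M^{-1}\sum'\omega_x^2\le Cg_N^4\eta^{-4}N^{-3}$. Hence $M^{-1}\sum'\omega_x\le Cg_N^2\eta^{-2}N^{-1}$. By \eqref{eq:j}, \eqref{eq:exchange} and \eqref{eq:pair},
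\[
\Delta+\frac m4\E w_x^2\le C\omega_x .
\]
As $\Delta\ge0$, this proves \eqref{eq:w2}.

Let $A'=\{-e_1,0,e_1,\dots,(|A|-2)e_1\}$. Conditioning on $\cF_x$ gives $|\E\sigma_{A'+x}|\le\E w_x^2+C\omega_x$, so \eqref{eq:moments} holds for $A'$. The set $A$ is obtained from $A'$ by at most $C_{|A|}R$ exchanges within $[-R,R]^d$. By \eqref{eq:exchange}, each exchange changes the left side of \eqref{eq:moments} by at most $C(N\cP(I_K))^{1/2}$.
\end{proof}

\section{Proofs for the maximal current phase and its boundary}\label{sec:d3}

In this section $d\ge3$ and $M/n\to\infty$.

\subsection{A Riccati inequality}

Let $N=N(n)\le n$ tend to infinity. Define $v_N$ on $[0,1]$ by $v_N(k/N)=N(\rho(k)-1/2)$ and linear interpolation, with $v_N$ constant on $[0,1/N]$. Note that $|\rho(K)-1/2|\le U_K^{1/3}$. By \eqref{eq:exchange} and \eqref{eq:K}, the sequence $v_N$ is bounded in $H^1_{\rm loc}(0,1)$. By \eqref{eq:w2}, $N^2\Delta$ is bounded. So every subsequence has a further subsequence along which
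\begin{equation}\label{eq:subseq}
N^2\Delta\to\lambda\ge0,\qquad v_N\to v\in H^1_{\rm loc}(0,1)\quad\text{locally uniformly.}
\end{equation}

\begin{proposition}\label{prop:fick}
Assume \eqref{eq:subseq}, and put $V=-Dv'-mv^2-\lambda$. Then $V\ge0$ almost everywhere, and
\begin{equation}\label{eq:lsc}
4D\int_0^1(v')^2\le\limsup N^3\cP([1,n]).
\end{equation}
If $N=n$ and $V=0$, then $\Var(h_n(x)-h_n(1/2))\to0$ for every $x\in(0,1)$.
\end{proposition}

\begin{proof}
Let $\varphi$ be smooth with compact support in $(\eta,1-\eta)$, and use the notation of Section \ref{sec:scale}. In this proof constants may depend on $\varphi$ and $\eta$. For a finite set $A\subset\Z^d$ and large $n$, define
\begin{equation}\label{eq:psiN}
\psi_N(A)=N\sum_k\varphi(k/N)\,\E\sigma_{A+ke_1}.
\end{equation}
Then $\cL\psi_N(A)=0$, and
\[
\psi_N(\{e_1\})-\psi_N(\{0\})\to\Gamma:=2\int\varphi v' .
\]
Let $|A|\ge2$. By \eqref{eq:moments}, $\psi_N(A)$ is bounded, and a summation by parts gives $\psi_N(A+e_1)-\psi_N(A)=O(1/N)$. Along a further subsequence, $\psi_N$ therefore converges pointwise to a function $\psi$ on $X$. By \eqref{eq:source},
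\[
-\cL\psi=\frac{m\Gamma}2\mathbf 1_E .
\]

For each nonempty $A$, we have $\E\sigma_{A+ke_1}=O(1/N)$ uniformly in $k\in[\eta N,(1-\eta)N]$. So for a fixed box $Q$ and a fixed family $\mathcal B$, translated by $ke_1$, the factor in \eqref{eq:bessel} tends to $1$ uniformly in $k$. Apply the Cauchy--Schwarz inequality to the sum in \eqref{eq:psiN}, let $n\to\infty$, and then let $Q$ and $\mathcal B$ increase. Including the term $B=\emptyset$, we get
\begin{equation}\label{eq:energy}
s_1\Gamma^2+\cE(\psi)\le\int\varphi^2\cdot\limsup N^3\cP(I_K)<\infty .
\end{equation}
By Proposition \ref{prop:corrector}, $\psi=\frac{m\Gamma}2\chi+\kappa_i$ on $X_i$, for some constants $\kappa_i$. The left side of \eqref{eq:energy} thus equals $D\Gamma^2$. Taking the supremum over $\varphi$ gives \eqref{eq:lsc}.

Next, averaging \eqref{eq:j} against $\varphi$ gives
\begin{equation}\label{eq:fick}
\lambda\int\varphi=-\frac m4\psi(E)-\frac{s_1}2\Gamma=-\frac m4\kappa_2-D\int\varphi v' .
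\end{equation}
It remains to identify $\kappa_2$, which is the limit as $R\to\infty$ of the average of $\psi(\{0,y\})$ over $y\in P_R(0)$. We have
\[
\E[\sigma_x\bar\sigma_{P_R(x)}]=\E w_x^2+\E\big[w_x\,\E[\bar\sigma_{P_R(x)}-\sigma_x\mid\cF_x]\big]+\E c_x^R .
\]
Multiply by $NM^{-1}\varphi(x_1/N)$ and sum over $x$. For the second term, apply \eqref{eq:exchange} along paths from $x$ to $P_R(x)$ that begin with the step $-e_1$. With \eqref{eq:w2} and \eqref{eq:K}, its contribution is at most $C_RN\cdot N^{-1/2}\cdot N^{-3/2}$. By Lemma \ref{lem:cov} and \eqref{eq:K}, the third term contributes at most
\[
C\big(R^{2-d}+N\ell^{1-d}\big)^{1/2}.
\]
Here $N\ell^{1-d}=N/\min(M,K^{d-1})\to0$. Letting $n\to\infty$ and then $R\to\infty$, we find
\[
\kappa_2=\lim\frac NM\sum_x\varphi(x_1/N)\,\E w_x^2 .
\]
Since $\E w_x=2v_N(x_1/N)/N$, equation \eqref{eq:fick} becomes
\begin{equation}\label{eq:V}
\int\varphi V=\frac m4\lim\frac NM\sum_x\varphi(x_1/N)\Var(w_x).
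\end{equation}
The left side does not depend on the further subsequence, so \eqref{eq:V} holds along the sequence in \eqref{eq:subseq}. It shows that $V\ge0$.

Finally, let $N=n$ and $V=0$. Let $S$ be the set of sites that contribute to $h_n(x)-h_n(1/2)$, and choose $\varphi\ge0$ equal to $1$ on the corresponding layers. Write $\sigma_y=(\sigma_y-w_y)+w_y$. The martingale differences are orthogonal and $|S|\le nM$, so
\[
\Var\Big(\frac1M\sum_{y\in S}\sigma_y\Big)\le\frac{2n}M+\frac{2n}M\sum_{y\in S}\Var(w_y).
\]
This tends to zero by \eqref{eq:V}.
\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

For $a_0,a_1\in[0,\infty]$, not both zero, define $\lambda(a_0,a_1)$ as the unique $\lambda>0$ such that
\[
\int_{-a_1}^{a_0}\frac{D\,dy}{\lambda+my^2}=1,
\]
and put $\lambda(0,0)=0$. This is the only $\lambda\ge0$ for which \eqref{eq:riccati} has a solution on $(0,1)$ with $v(0+)=a_0$ and $v(1-)=-a_1$. That solution is unique, and we denote it by $v^{a_0,a_1}$.

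\begin{theorem}\label{T4}
Suppose that $n(\rho_a-1/2)\to a_0\in[0,\infty]$ and $n(1/2-\rho_b)\to a_1\in[0,\infty]$. Then $n^2\Delta\to\lambda(a_0,a_1)$, and $v_n\to v^{a_0,a_1}$ locally uniformly in $(0,1)$. For $x\in(0,1)$,
\[
h_n(x)-h_n(1/2)\to\int_{1/2}^xv^{a_0,a_1}(y)\,dy\quad\text{in }L^2 .
\]
\end{theorem}

\begin{proof}
Take $N=n$ and a subsequence as in \eqref{eq:subseq}. By Proposition \ref{prop:fick}, it suffices to show that $V=0$, $v(0+)=a_0$ and $v(1-)=-a_1$.

Suppose first that $a_0,a_1<\infty$. By \eqref{eq:global} and \eqref{eq:exchange}, the sequence $v_n$ is bounded in $H^1[0,1]$, and $v(0)=a_0$, $v(1)=-a_1$. By \eqref{eq:global} and \eqref{eq:lsc},
\[
\int_0^1(-v')V=D\int_0^1(v')^2-\lambda(a_0+a_1)-\frac m3(a_0^3+a_1^3)\le0 .
\]
On the other hand, $-Dv'=V+mv^2+\lambda\ge V\ge0$. Hence $V=0$.

Now suppose that $a_0+a_1=\infty$. Replace $\rho_a$ by $\min(\rho_a,1/2+R/n)$ and $\rho_b$ by $\max(\rho_b,1/2-R/n)$. By Section \ref{sec:compare} this does not increase the current. The first case therefore gives $\lambda\ge\lambda(a_0\wedge R,a_1\wedge R)$, and letting $R\to\infty$ we obtain $\lambda\ge\lambda(a_0,a_1)>0$. The function $v$ is decreasing, and $-a_1\le v\le a_0$ by \eqref{eq:sandwich}. Consequently,
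\[
1+\int_0^1\frac V{\lambda+mv^2}=\int_{v(1-)}^{v(0+)}\frac{D\,dy}{\lambda+my^2}\le\int_{-a_1}^{a_0}\frac{D\,dy}{\lambda+my^2}\le1 .
\]
As $V\ge0$, equality holds throughout. This gives $V=0$ and the boundary values.
\end{proof}

Solving \eqref{eq:riccati} for $(a_0,a_1)=(\infty,\infty)$, $(\infty,0)$ and $(0,\infty)$ yields Theorems \ref{T1} and \ref{T2}, except for \eqref{eq:krug}.

\begin{proof}[Proof of \eqref{eq:krug}]
Apply Proposition \ref{prop:fick} with $N=2k$. Every limit $v$ satisfies $Dv'\le-mv^2$. If $v(1/2)>0$, then $v>0$ and $(1/v)'\ge m/D$ on $(0,1/2]$. So $v(1/2)\le2D/m$ in all cases, that is,
\[
\limsup k\big(\rho_n(k)-1/2\big)\le D/m .
\]
For the lower bound, fix an integer $R\ge2$. Consider the system of length $Rk$ with the same $L,\alpha,\gamma$, and with $\beta=1$, $\delta=0$. Couple its exits with the forward jump attempts from layer $Rk$ in the original system. This shows that its steady state is stochastically smaller than the marginal of $\pi_n$ on the first $Rk$ layers. Theorem \ref{T4} for the shorter system gives
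\[
\liminf k\big(\rho_n(k)-1/2\big)\ge\frac Dm\,\frac\pi R\cot\frac\pi R .
\]
Now let $R\to\infty$.
\end{proof}

\begin{remark}
The proof also gives the leading term of the pair correlations. Since $V=0$, we have $\kappa_2=4\int\varphi v^2$. Hence, in the setting of Theorem \ref{T4}, for every $y\in\Z^d\setminus\{0\}$ and $\varphi\in C_c^\infty(0,1)$,
\[
n\sum_k\varphi(k/n)\Cov(\tau_{ke_1},\tau_{ke_1+y})\to\frac m4\,\chi(\{0,y\})\int\varphi\,(v^{a_0,a_1})' .
\]
\end{remark}

\section{Proof for the critical dimension}\label{sec:d2}

Let $d=2$. The upper bound on the current in Theorem \ref{T3} is \eqref{eq:w2} with $N=n$ and $\eta=1/8$. The bound on the density follows from $|\rho(k)-1/2|\le U_k^{1/3}$, Proposition \ref{prop:main} and H\"older's inequality.

For the lower bound, we show that a density gradient produces more entropy, by a factor of order $\sqrt{\log n}$, than it would in a diffusive system. The mechanism is the one behind the lower bound of Landim, Quastel, Salmhofer and Yau \cite{LQSY} on the equilibrium diffusivity, which was sharpened in \cite{Yau}.

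By monotonicity of the current, we may assume that $\rho_a=1-\rho_b=1/2+a/n$ with $a=c_0\sqrt{\log n}$. The constant $c_0\le1$ will be chosen at the end. Let $\Pi$ be one plus the left side of \eqref{eq:global}. By \eqref{eq:global} and \eqref{eq:w2},
\begin{equation}\label{eq:Pi}
\Pi\le C(1+an^2\Delta+a^3)\le C\log^3n .
\end{equation}
Let $\eta=(\log n)^{-4}$. Choose $0\le\varphi\le1$ with Lipschitz constant $1/\eta$, equal to $1$ on $[3\eta,1-3\eta]$ and to $0$ outside $[2\eta,1-2\eta]$. Define $\psi_n$ by \eqref{eq:psiN} with $N=n$. By \eqref{eq:exchange} and \eqref{eq:Pi},
\[
\Gamma_n:=\psi_n(\{e_1\})-\psi_n(\{0\})=-4a+O\big(\sqrt{\eta\Pi}+\sqrt{\Pi/n}\big)=-4a+o(1).
\]

Let $R=\lfloor n^{1/10}\rfloor$ and $Q=[-20R,20R]^2$. On the classes in $X_2\cup X_3$ of diameter at most $10R$, define $\psi$ as the value of $\psi_n$ at a representative containing the origin. Summation by parts and \eqref{eq:moments} show that $|\psi-\psi_n|\le R^2n^{-1+o(1)}$ at every representative contained in $Q$. By \eqref{eq:source},
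\begin{equation}\label{eq:approx}
-\cL\psi=\frac{m\Gamma_n}2\mathbf 1_E+O\big(R^2n^{-1+o(1)}\big)
\end{equation}
on pairs of diameter at most $R$.

By \eqref{eq:sandwich}, the marginal of $\pi$ on a translate of $Q$ is within $CR^2a/n$ of the uniform measure in total variation. Apply \eqref{eq:bessel} to the $O(R^4)$ sets $B\subset Q$ with $|B|\in\{1,2\}$, and argue as for \eqref{eq:energy}. Since $R^6a/n\to0$, the energy of $\psi$ on its domain is at most $C\Pi$.

Put $\Psi(z,y)=\psi(\{0,z,y\})$ for $z,y\in[-2R,2R]^2$. Where points coincide, separate them as in the proof of Lemma \ref{lem:const}. The Dirichlet energy of $\Psi$ on this four-dimensional cube is at most $C\Pi$. Let $\bar\Psi(y)$ be the average of $\Psi(z,y)$ over $z$. Effective resistances in a square of side $4R$ are $O(\log R)$, so
\[
\sum_y\big(\Psi(e_1,y)-\bar\Psi(y)\big)^2\le C\Pi\log R .
\]
The energy of $\bar\Psi$ is at most $C\Pi/R^2$. By the Poincar\'e inequality, there is therefore a constant $\kappa$ such that
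\begin{equation}\label{eq:trace}
\sum_y\big(\Psi(e_1,y)-\kappa\big)^2\le C\Pi\log R .
\end{equation}

With $\Omega=\log R$, consider the even test function
\[
f(y)=\Big(\log\frac R{\varrho(y)}\Big)_+,\qquad\varrho(y)^2=y_1^2+\Omega y_2^2+\Omega .
\]
Its increments in the two directions are $O(1/\varrho)$ and $O(\sqrt\Omega/\varrho)$, and $\sum_{\varrho\le2R}\varrho^{-2}\le C\sqrt\Omega$. So for large $n$,
\begin{equation}\label{eq:f}
f(e_1)\ge\frac\Omega2,\qquad\sum_y\Big[\Omega\big(f(y)-f(y-e_1)\big)^2+\big(f(y)-f(y-e_2)\big)^2\Big]\le C\Omega^{3/2}.
\end{equation}
Multiply \eqref{eq:approx} at the class of $\{0,y\}$ by $f(y)$, and sum over $X_2$. The error terms add up to $o(1)$. After a summation by parts, the first sum in \eqref{eq:L} contributes at most $C\Omega^{3/4}\sqrt\Pi$ in absolute value. The second sum contributes
\[
-\frac m2\sum_{y\notin E}\big(f(y)-f(y-e_1)\big)\Psi(e_1,y).
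\]
The coefficients here add up to zero, so we may subtract $\kappa$ from $\Psi$. By \eqref{eq:trace} and \eqref{eq:f}, this contribution is also at most $C\Omega^{3/4}\sqrt\Pi$ in absolute value.

We conclude that $a\Omega\le C\Omega^{3/4}\sqrt\Pi$. With \eqref{eq:Pi}, this gives
\[
a^2\sqrt{\log n}\le C\big(1+an^2\Delta+a^3\big).
\]
If $c_0$ is small and $n$ is large, the terms $1$ and $a^3$ can be absorbed into the left side. Then $n^2\Delta\ge c\log n$, and Theorem \ref{T3} is proved.

\appendix
\section{The corrector equation}\label{app}

We prove Proposition \ref{prop:corrector}, so $d\ge3$. The decomposition by degree and estimates of the type \eqref{eq:hardy}--\eqref{eq:sector} are due to Landim and Yau \cite{LY} and to Sethuraman, Varadhan and Yau \cite{SVY}; see also \cite{HTV} for the truncation in the degree. We include the details because we need uniqueness among all solutions of finite energy.

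Let $\langle\cdot,\cdot\rangle$ be the inner product of the counting measure on $X$. Let $S\psi$ be the first sum in \eqref{eq:L}, and let $T\psi(A)=\frac m2\sum_b\epsilon_b(A)\psi(A\cup b)$. For finitely supported functions, we have $\langle\psi,-S\psi\rangle=\cE(\psi)$ and
\begin{equation}\label{eq:T}
\langle f,T\psi\rangle=\frac m2\sum_{B\cap E=\emptyset}\big(f(B\cup\{0\})-f(B\cup\{e_1\})\big)\psi(B\cup E).
\end{equation}
It follows that
\[
T^*f(A)=\frac m2\sum_{x\in A}\big(\mathbf 1_{x-e_1\in A}-\mathbf 1_{x+e_1\in A}\big)f(A\setminus\{x\})=\frac m2\sum_b\epsilon_b(A)f(A\setminus b).
\]
Thus $\cL=S+T-T^*$.

The walk generated by $S$ on $X_2=(\Z^d\setminus\{0\})/\pm$ is transient. Its Green function $G$ with pole $E$ is positive and bounded, and satisfies $-SG=\mathbf 1_E$. For $A\in X_i$, let $W(A)$ be the sum of $G$ over the two-point subsets of $A$. Then $W\le Ci^2$, and $-SW(A)$ is the number of translates of $E$ contained in $A$. For finitely supported $\psi$, the elementary inequality $\langle\psi^2/W,-SW\rangle\le\cE(\psi)$ gives
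\begin{equation}\label{eq:hardy}
\sum_{B\cap E=\emptyset}\psi(B\cup E)^2\le Ci^2\,\cE(\psi)\qquad\text{for $\psi$ on $X_i$.}
\end{equation}
Let $\mathcal H_i$ be the completion, in the norm $\cE^{1/2}$, of the finitely supported functions on $X_i$. By \eqref{eq:hardy} and the connectedness of $X_i$, point evaluations are continuous on $\mathcal H_i$. The right side of \eqref{eq:T} converges absolutely for $f\in\mathcal H_i$ and $\psi\in\mathcal H_{i+1}$, and
\begin{equation}\label{eq:sector}
|\langle f,T\psi\rangle|\le Ci\,\cE(f)^{1/2}\cE(\psi)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:const}
Every function of finite energy on $X_i$ is the sum of a constant and an element of $\mathcal H_i$. Elements of $\mathcal H_2$ vanish at infinity.
\end{lemma}

\begin{proof}
For $y=(y_2,\dots,y_i)\in\Z^{d(i-1)}$, let $A(y)$ be the set obtained from $0,y_2,\dots,y_i$ by moving coinciding points a distance at most $i$, so that all points become distinct. If $y,y'$ are neighbors, then $A(y')$ is obtained from $A(y)$ by a bounded number of exchanges. Each edge of $X_i$ is used boundedly often in this way, with bounds that depend only on $i$ and $d$. Hence $\Psi(y)=\psi(A(y))$ has Dirichlet energy at most $C_i\cE(\psi)$.

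Since $d(i-1)\ge3$, the Sobolev and Hardy inequalities on the lattice show that $\Psi$ has a limit $\kappa$ at infinity, and that
\[
\sum_y\frac{(\Psi(y)-\kappa)^2}{1+|y|^2}<\infty .
\]
Multiply $\psi-\kappa$ by a cutoff that decreases linearly from $1$ to $0$ as the diameter increases from $R$ to $2R$. The products converge to $\psi-\kappa$ in energy as $R\to\infty$, which proves the first claim. The second follows from the Sobolev inequality.
\end{proof}

\begin{lemma}\label{lem:identity}
Suppose that $\cE(\psi)<\infty$, that $-\cL\psi=t\mathbf 1_E$, and that the restriction $\psi_i$ of $\psi$ to $X_i$ belongs to $\mathcal H_i$ for every $i$. Then $\cE(\psi)=t\psi(E)$.
\end{lemma}

\begin{proof}
Pair the equation on $X_i$ with finitely supported approximations of $\psi_i$, and pass to the limit using \eqref{eq:sector}. With $\psi_1=0$, this gives
\[
\cE(\psi_i)-\langle\psi_i,T\psi_{i+1}\rangle+\langle\psi_{i-1},T\psi_i\rangle=t\psi(E)\mathbf 1_{i=2}.
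\]
Summing over $i\le l$, we obtain
\[
\Big|\sum_{i=2}^l\cE(\psi_i)-t\psi(E)\Big|=|\langle\psi_l,T\psi_{l+1}\rangle|\le Cl\big(\cE(\psi_l)+\cE(\psi_{l+1})\big).
\]
Because $\sum_i\cE(\psi_i)<\infty$, the right side tends to zero along a subsequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:corrector}]
For $\mu>0$, let
\[
\chi_\mu(A)=\int_0^\infty e^{-\mu t}\sum_{x\in\Z^d}\E^{\rm eq}\big[\sigma_{E+x}(0)\,\sigma_A(t)\big]dt .
\]
We claim that
\begin{equation}\label{eq:resolvent}
(\mu-\cL)\chi_\mu=\mathbf 1_E,\qquad\mu\langle\chi_\mu,\chi_\mu\rangle+\cE(\chi_\mu)\le\chi_\mu(E).
\end{equation}
On a large discrete torus, the analogue of $\chi_\mu$ is the sequence of coefficients, in the orthonormal basis $(\sigma_A)$, of the adjoint resolvent applied to $\sum_x\sigma_{E+x}$. There the first relation is the resolvent equation, and the second is the energy identity divided by the volume. For fixed $A$, the sum over $x$ on a large torus is bounded by $1$, because the semigroup is a contraction. By the finite speed of propagation, it converges to the sum on $\Z^d$ as the torus grows. Dominated convergence and Fatou's lemma now give \eqref{eq:resolvent}.

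The restriction of $\chi_\mu$ to $X_i$ is square summable, so it lies in $\mathcal H_i$. By \eqref{eq:hardy}, $\chi_\mu(E)^2\le C\cE(\chi_\mu)$, and hence $\cE(\chi_\mu)\le C$. Thus $\chi_\mu$ has weak limit points in $\bigoplus_i\mathcal H_i$ as $\mu\downarrow0$, and each of them solves $-\cL\chi=\mathbf 1_E$. By Lemma \ref{lem:identity} with $t=0$, there is only one such solution in this space. Therefore $\chi_\mu(E)\to\chi(E)$, which is (2).

Part (1) follows from Lemmas \ref{lem:const} and \ref{lem:identity}, since $\chi\ne0$. For (3), subtract from $\psi-t\chi$ the constants given by Lemma \ref{lem:const}. The resulting function is annihilated by $\cL$, so it vanishes by Lemma \ref{lem:identity}.
\end{proof}

\end{document}
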